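\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{facts}[theorem]{Facts}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
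\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\df}{def}

\title[Integrable cotangent bundles]{Integrable cotangent bundles: affine Dynkin diagrams and Hitchin morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth zero locus of a completely reducible homogeneous bundle, defined by a semisimple vector in a Vinberg representation. We prove that $T^*X$ has an equidimensional Lagrangian fibration. For a stable vector it is a Hitchin morphism, and its general fibre is open in an abelian variety. The intersection of two quadrics is one instance. Others are the general hyperplane sections of the adjoint varieties and of $\LG(4,8)$, $\Gr(4,8)$, $\Gr(3,9)$ and $\OG(8,16)$. For a large class of complete intersections in homogeneous spaces we prove a converse, governed by the division of Dynkin diagrams into finite, affine and indefinite type.
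\end{abstract}

\maketitle

\section{Introduction}

The symmetric tensors on a projective manifold $X$ of dimension $n$ form a Poisson algebra
\[
S(X)=H^0(X,S^\bullet T_X)=H^0(T^*X,\cO).
\]
We call $T^*X$ \emph{completely integrable} if $S(X)$ contains $n$ algebraically independent commuting elements. By a classical theorem of N.~Hitchin \cite{Hit87}, moduli spaces of bundles on curves have this property. A more recent example comes from projective geometry:

\begin{theorem}[\cite{BEHLV}]\label{thm.BEHLV}
Let $X\subset\PP^{n+2}$, $n\geq 2$, be a smooth intersection of two quadrics. Then $S(X)$ is a polynomial ring in $n$ variables, and $T^*X\to\Spec S(X)$ is a Lagrangian fibration. If $X$ is general, the general fibre is an abelian variety minus a subset of codimension at least two.
\end{theorem}

V.~Benedetti, A.~H\"oring and J.~Liu \cite{BHL} identified this map with the Hitchin morphism of a moduli space of twisted Spin-bundles; see also \cite{Hit25}. Their argument uses the hyperelliptic curve attached to the pencil, so it is special to quadrics. Already \cite[\S 1.1]{BEHLV} points out that a conceptual explanation of Theorem~\ref{thm.BEHLV} is missing. This leads to:

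\begin{question}\label{question}
Which Fano manifolds have a completely integrable cotangent bundle, and what distinguishes the intersection of two quadrics from other complete intersections?
\end{question}

In this paper we show that the distinguishing feature is a cyclic grading of a simple Lie algebra, that is, a marked affine Dynkin diagram.

\subsection{General background}

Let $G$ be a simply connected simple group with an automorphism $\theta$ of order $m\geq1$, and let $\fg=\bigoplus_{j\in\ZZ/m}\fg_j$ be the eigenspace decomposition. The connected reductive group $K=G^\theta$ acts on $V=\fg_1$. This is a \emph{Vinberg representation} \cite{Vin}. The orbit of $v\in V$ is closed if and only if $v$ is semisimple in $\fg$. If in addition the stabiliser of $v$ is finite, then $v$ is called \emph{stable}.

Let $Y$ be a flag variety of $K$, and let $\cE$ be a completely reducible homogeneous quotient bundle of $V\otimes\cO_Y$. Suppose that the section of $\cE$ given by $v\in V$ is transversal, and let $X$ be a connected component of its zero locus.

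For the involution of $\mathfrak{sl}_{n+3}$ fixing $\mathfrak{so}_{n+3}$, we may take for $Y$ a quadric and $\cE=\cO_Y(2)$. Then $X$ is an intersection of two quadrics.

\subsection{The Lagrangian fibration}

Our first result holds for all $\fg$, $\theta$, $Y$ and $\cE$.

\begin{theorem}\label{thm.fibration}
If $v$ is semisimple, there is a surjective equidimensional Lagrangian fibration
\[
\Phi\colon T^*X\longrightarrow\cB
\]
onto a normal affine cone. In particular $T^*X$ is completely integrable.
\end{theorem}

For stable vectors the fibration has a modular interpretation.

\begin{theorem}\label{thm.modular}
Assume that $v$ is stable.
\begin{enumerate}
\item $T^*X$ is a symplectic open subset of a moduli space $\cM$ of Higgs bundles on $\PP^1$, with a parahoric structure at $0$ and an irregular pole at $\infty$. The map $\Phi$ is the restriction of the normalised Hitchin morphism of $\cM$.
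\item The general fibre of $\Phi$ is an open subset of an abelian variety.
\end{enumerate}
\end{theorem}

For the intersection of two quadrics, $\Phi$ is the map of Theorem~\ref{thm.BEHLV}, so it depends only on $X$. The same is true for six sporadic families of Fano manifolds of Picard number one. Here $\OG(k,2k)$ denotes the spinor variety in its minimal embedding.

\begin{theorem}\label{thm.sporadic}
Let $X$ be a general hyperplane section of
\[
\LG(4,8),\qquad \Gr(4,8),\qquad \Gr(3,9)\qquad\text{or}\qquad\OG(8,16),
\]
or a general linear section of codimension $2$ in $\LG(3,6)$ or of codimension $4$ in $\OG(5,10)$. Then $S(X)$ is finitely generated and Poisson commutative, and
\[
T^*X\longrightarrow\Spec S(X)
\]
is the Hitchin morphism $\Phi$. Its general fibre is an abelian variety minus a subset of codimension at least two.
\end{theorem}

\subsection{Complete intersections}

Let $Y\not\cong\PP^N$ be the homogeneous space of Picard number one attached to a long simple root $\alpha$. Denote by $\Gamma_c(Y)$ the diagram obtained from its Dynkin diagram by joining $\alpha$, with a simple edge, to an end of the diagram $A_c$.

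Let $\df(Y)$ be the dual defect of the variety of lines through a point of $Y$. It vanishes for instance for quadrics, Lagrangian Grassmannians and adjoint varieties, and it equals $|N-2k|$ for $\Gr(k,N)$.

\begin{theorem}\label{thm.trichotomy}
Let $X\subset Y$ be a general complete intersection of codimension $c\geq 1$. Assume that $X$ is Fano of index at least two and that $\dim X\geq3$.
\begin{enumerate}
\item Suppose that $X$ is not a linear section. Then $T^*X$ is completely integrable if and only if $Y$ is a quadric and $X$ has multidegree $(2,1,\dots,1)$, so that $X$ is an intersection of two quadrics.
\item Suppose that $X$ is a linear section and $c\geq\df(Y)$.
\begin{itemize}
\item If $\Gamma_c(Y)$ is of finite type, then $T_X$ is big.
\item If $\Gamma_c(Y)$ is affine, then $T_X$ is not big and $T^*X$ is completely integrable.
\item If $\Gamma_c(Y)$ is indefinite, then $T_X$ is not big and $T^*X$ is not completely integrable.
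\end{itemize}
\end{enumerate}
\end{theorem}

The affine cases are listed in Example~\ref{ex.linear}. They are completely integrable without any assumption on $\df(Y)$.

\begin{remark}
Theorem~\ref{thm.trichotomy} does not treat short roots, index one, or linear sections with $c<\df(Y)$, such as the hyperplane section of $\Gr(3,10)$. We also do not decide whether the algebras in Theorem~\ref{thm.sporadic} are polynomial rings.
\end{remark}

\subsection{Earlier work}

Our commuting functions are those of Manakov \cite{Man} and Mishchenko--Fomenko \cite{MF}, in the loop algebra form of \cite{AvM}. Their completeness on coadjoint orbits is studied in \cite{PY18,PY19}. What we add is that they descend to $T^*X$ and remain complete there. The proof of completeness adapts Ginzburg's argument for the global nilpotent cone \cite{Gin}.

The varieties $X$ are Hessenberg varieties in the sense of \cite{GKM}, and Vinberg representations were used to study Mukai varieties in \cite{DM}. The space $\cM$ is a parahoric and twisted version of the spaces in \cite{BBMY}; see also \cite{OY}. Lemma~\ref{lem.extension} follows the method of Faltings \cite{Fal}.

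The divisor used in Section~\ref{s.ci} is the total dual variety of minimal rational tangents. It was related to the Hitchin discriminant in \cite{HR}, and to the bigness of $T_X$ in \cite{HLS,FL}. For many complete intersections and Mukai manifolds it was already known that $T_X$ is not big \cite{HLS,SZ}.

\section{Graded Lie algebras and zero loci}

We work over $\CC$. A \emph{Lagrangian fibration} is a dominant morphism whose general fibre is irreducible and Lagrangian; it need not be proper. The Killing form is denoted by $\langle\ ,\ \rangle$ and the adjoint action by $g\cdot\xi$. Put $\fk=\fg_0$. The Killing form identifies $\fk^*$ with $\fk$ and $V^*$ with $\fg_{-1}$.

\begin{setup}\label{setup}
Write $Y=K/P$, and let $\fn$ be the nilradical of $\fp$. The fibre of $\cE^*$ at the base point is a $P$-submodule $\fa\subset\fg_{-1}$. Complete reducibility means that
\begin{equation}\label{eq.na}
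[\fn,\fa]=0 .
\end{equation}
For $y\in Y$ we denote by $\fp_y,\fn_y,\fa_y$ the corresponding conjugates. Then $X$ is a component of $\{y\mid\langle v,\fa_y\rangle=0\}$, of dimension $n=\dim Y-\dim\fa$.
\end{setup}

We have $T^*Y=\{(y,\xi)\mid\xi\in\fn_y\}$, and $(y,\xi)\mapsto\xi$ is the moment map. For $a\in\fa_y$, the derivative of the equation $\langle v,a\rangle$ along $b\in\fk$ is $\langle v,[b,a]\rangle=\langle b,[a,v]\rangle$. Hence
\begin{equation}\label{eq.cotangent}
[\fa_y,v]\subset\fn_y\qquad\text{and}\qquad T^*_yX=\fn_y/[\fa_y,v]\qquad(y\in X).
\end{equation}
The Liouville forms of $T^*Y$ and $T^*X$ have the same pull-back to $T^*Y|_X$. Thus $T^*X$ is the symplectic reduction of this coisotropic submanifold.

\subsection{Loop algebras}

Let $\hat\fg$ be the Lie algebra of Laurent series $\sum\eta_jz^j$ with $\eta_j\in\fg_j$. It belongs to the twisted loop group $\hat G=G(\CC((z)))^{\mu_m}$. We equip it with the constant term of the Killing form, and we put $t=z^{-1}$.

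\begin{facts}[{\cite[Chapter 8]{Kac}}]\label{facts.Kac}
The roots of $\hat\fg$ form an affine root system whose simple roots have non-negative degree in $z$. Those of degree $0$ are the simple roots of $K$. The negatives of those of degree $1$ are the highest weights of the irreducible summands of $\fg_{-1}$.

Conversely, let $\beta$ be a node of an affine Dynkin diagram. Then there is a pair $(\fg,\theta)$ with this diagram for which $\beta$ has degree $1$ and the other simple roots have degree $0$.
\end{facts}

\subsection{Examples}

For $m\leq 2$ a general element of $V$ is semisimple \cite{KR}.

\begin{example}\label{ex.classical}
The pair $(\mathfrak{sl}_N,\mathfrak{so}_N)$, with $\cE=S^2U^*$ on $\OG(k,N)$, gives the varieties of linear spaces on an intersection of two quadrics. The pair $(\mathfrak{sl}_{2N},\mathfrak{sp}_{2N})$, with $\cE=\wedge^2U^*$, gives the varieties of subspaces isotropic for a pencil of skew forms. These include the linear sections of codimension two of $\Gr(2,2N)$.
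\end{example}

\begin{example}\label{ex.linear}
Suppose that $\Gamma_c(Y)$ is affine, and let $\beta$ be the new node adjacent to $\alpha$. Facts~\ref{facts.Kac} give a grading with $V=\CC^c\otimes H^0(Y,\cO(1))$. Taking $\cE=\CC^c\otimes\cO_Y(1)$, we obtain the linear sections of codimension $c$ of $Y$. Those of dimension at least three are the following.
\[
\begin{array}{c|l|l}
c&Y&(\fg,m)\\ \hline
1&\text{adjoint varieties}&(\fg,1)\\
1&\LG(4,8),\ \Gr(4,8),\ \OG(8,16)&(E_6,2),\ (E_7,2),\ (E_8,2)\\
1&\Gr(3,9)&(E_8,3)\\
2&\LG(3,6),\ \Gr(3,6)&(F_4,2),\ (E_6,2)\\
2&\OG(6,12),\ E_7/P_7,\ \Gr(2,8)&(E_7,2),\ (E_8,2),\ (E_8,4)\\
3&\Gr(2,6),\ E_6/P_1&(E_7,3),\ (E_8,3)\\
4&\OG(5,10)&(E_8,4)
\end{array}
\]
In the six cases of Theorem~\ref{thm.sporadic} a general $v$ is stable \cite{RLYG}. For $c=3$ the generic stabiliser is reductive \cite{Ela}, so a general $v$ is semisimple by Popov's criterion \cite{Pop}. The case of $\Gr(2,8)$ is covered by Example~\ref{ex.classical}, and all remaining entries have $m\leq2$. So Theorem~\ref{thm.fibration} applies to the general member of each family.
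\end{example}

\section{The Lagrangian fibration}

In this section $v$ is semisimple.

\subsection{Commuting functions}

The centraliser $\fk^v$ is reductive. Let $\nu\colon\fk\to\fk^v$ be the orthogonal projection, and fix a regular semisimple element $u$ of $\fk^v$. We consider the functions of $\xi\in\fk$ given by the coefficients of the positive powers of $t$ in
\begin{equation}\label{eq.hamiltonians}
f(v+t\xi)\qquad\text{and}\qquad f'(u+t\nu(\xi)).
\end{equation}
Here $f$ and $f'$ run over homogeneous generators of the invariant polynomials on $\fg$ and on $\fk^v$. If $v$ is stable, the second family is empty.

\begin{lemma}\label{lem.commute}
These functions Poisson commute, and they descend from $T^*Y|_X$ to commuting elements of $S(X)$.
\end{lemma}

\begin{proof}
\emph{Step 1. Commutativity.} Let $h(\xi)$ be the coefficient of $z^l$ in $f(zv+\xi)$. The Laurent polynomial $z^{-l}\nabla f(zv+\xi)$ commutes with $zv+\xi$. Let $\phi_j$ be the $\fg_j$-component of its coefficient of $z^j$. Then $\phi_0=\nabla h(\xi)$ and
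\[
[\xi,\phi_j]+[v,\phi_{j-1}]=0 .
\]
Let $(\psi_j)$ belong to a second such function, and put $c_j=\langle\xi,[\phi_j,\psi_{-j}]\rangle$. Then
\[
c_j=-\langle[v,\phi_{j-1}],\psi_{-j}\rangle
=\langle\phi_{j-1},[v,\psi_{-j}]\rangle
=-\langle\phi_{j-1},[\xi,\psi_{1-j}]\rangle=c_{j-1}.
\]
Since $c_j=0$ for $j\gg0$, the bracket $c_0$ vanishes. The same computation applies to the second family, because $\nu$ is a Poisson map. Finally, the first family is $\fk^v$-invariant, so it commutes with every function of $\nu$.

\emph{Step 2. Descent.} Let $y\in X$, $\xi\in\fn_y$ and $a\in\fa_y$. By \eqref{eq.na},
\[
t[a,v]=t[a,v+t\xi].
\]
This vector is tangent to the adjoint orbit of $v+t\xi$. So the function $\xi\mapsto f(v+t\xi)$ on $\fn_y$ has derivative zero along $[a,v]$. Moreover $\nu([a,v])=0$. By \eqref{eq.cotangent} the functions descend, and symplectic reduction preserves their brackets.
\end{proof}

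\subsection{The zero fibre}

Let $H$ be a connected reductive subgroup of $G$, and let $\FF$ be the algebraic closure of a finitely generated extension of $\CC$. Let $\xi\in\fh(\FF)$ be nilpotent. Choose a parabolic subgroup $\Pi\subset H$ defined over $\CC$, and $g\in H(\FF)$ such that $g^{-1}\cdot\xi$ lies in the nilradical of $\operatorname{Lie}\Pi$. Put
\[
\lambda(\xi)=\langle\xi,dg\,g^{-1}\rangle\in\Omega_{\FF/\CC}.
\]
This expression does not change when $g$ is multiplied on the right by an element of $\Pi(\FF)$ or of $H(\CC)$. By the Bruhat decomposition it is therefore independent of $(g,\Pi)$. It is also the same for $H$ and for $G$: define $\Pi$ by a cocharacter, and use the parabolic subgroup of $G$ given by the same cocharacter.

\begin{lemma}\label{lem.residue}
Let $s\in\fh$ be semisimple and let $\xi\in\fh(\FF)$. Assume that $f(s+t\xi)=f(s)$ for every invariant polynomial $f$ on $\fh$. Let $\xi'$ be the projection of $\xi$ to $\fh^s$ along $[\fh,s]$. Then $\xi$ and $\xi'$ are nilpotent, and $\lambda(\xi)-\lambda(\xi')$ is exact.
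\end{lemma}

\begin{proof}
Choose a Borel subgroup $B=TU$ of $H$ with $s\in\operatorname{Lie}T$.

\emph{Step 1. A triangular form.} Over an algebraic closure of $\FF(t)$, the semisimple part of $s+t\xi$ is conjugate to $s$. The centraliser $H^s$ is connected, so its torsors over $\FF(t)$ are trivial \cite{Ste}. Hence the conjugation can be made over $\FF(t)$. The nilpotent part can then be moved into $\fu$ by $H^s(\FF(t))$.

We have $H(\FF(t))=H(\FF[t])B(\FF(t))$, and $B$ preserves $s+\fu$. So there is $g\in H(\FF[t])$ with
\begin{equation}\label{eq.triangular}
g^{-1}\cdot(s+t\xi)\in s+\fu\otimes\FF[t].
\end{equation}
A semisimple element of $s+\fu$ is $U$-conjugate to $s$. Thus we may assume that $g_0=g(0)$ lies in $H^s(\FF)$.

We now compute in two ways the coefficient of $t$ in the polynomial
\[
\omega(t)=\langle s+t\xi,dg\,g^{-1}\rangle\in\Omega_{\FF/\CC}[t],
\]
where $d$ acts on the coefficients only.

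\emph{Step 2. Expansion at $t=0$.} Write $g=(1+tb+\cdots)g_0$. The linear term of \eqref{eq.triangular} gives $g_0^{-1}\cdot(\xi-[b,s])\in\fu$, so $g_0^{-1}\cdot\xi'\in\fu$. Put $\gamma=dg_0\,g_0^{-1}$, a form with values in $\fh^s$. Then $\xi'$ is nilpotent and $\lambda(\xi')=\langle\xi,\gamma\rangle$. We have
\[
dg\,g^{-1}=\gamma+t(db+[b,\gamma])+\cdots\qquad\text{and}\qquad\langle s,[b,\gamma]\rangle=0.
\]
So the coefficient is $\lambda(\xi')+d\langle s,b\rangle$.

\emph{Step 3. Expansion at $t=\infty$.} By the Iwasawa decomposition, $g=g'z^\chi g''$ with $g'\in H(\FF[[z]])$, $\chi$ a cocharacter of $T$ and $g''\in U(\FF((z)))$. The logarithmic derivative of $z^\chi g''$ has values in $\fu$, which is orthogonal to $s+\fu$. Hence
\[
\omega(t)=\langle s+t\xi,dg'\,g'^{-1}\rangle .
\]
Moreover $g'^{-1}\cdot(s+t\xi)\in s+\fu\otimes\FF((z))$, so $g'(0)^{-1}\cdot\xi\in\fu$. Thus $\xi$ is nilpotent, and the coefficient is $\lambda(\xi)$.
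\end{proof}

\begin{proposition}\label{prop.isotropic}
The common zero locus in $T^*X$ of the functions \eqref{eq.hamiltonians} is isotropic.
\end{proposition}

\begin{proof}
Take an irreducible component, and let $(y,\xi)$ be the geometric generic point of its preimage in $T^*Y|_X$. The Liouville form restricts there to $\lambda(\xi)$.

Apply Lemma~\ref{lem.residue} with $s=v$. The subspaces $\fg^v$ and $[\fg,v]$ are graded, so $\xi'=\nu(\xi)$. Hence $\lambda(\xi)-\lambda(\nu(\xi))$ is exact. Next apply the lemma to $\fk^v$ with $s=u$. The projection of $\nu(\xi)$ is a nilpotent element of a Cartan subalgebra, so it is zero. Hence $\lambda(\nu(\xi))$ is exact, and $d\lambda(\xi)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.fibration}}

Let $\cA_0\subset S(X)$ be the graded algebra generated by the functions \eqref{eq.hamiltonians}. The set of points where the fibre of $T^*X\to\Spec\cA_0$ has local dimension greater than $n$ is closed and $\CC^*$-invariant. If it were non-empty it would meet the zero section, contradicting Proposition~\ref{prop.isotropic}. On the other hand $\dim\cA_0\leq n$, since $\cA_0$ is Poisson commutative. So $\dim\cA_0=n$, all non-empty fibres have pure dimension $n$, and the general one is Lagrangian.

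Let $\cA$ be the integral closure of $\cA_0$ in $S(X)$. It is normal, graded and finite over $\cA_0$, and its fraction field is algebraically closed in $\CC(T^*X)$. Thus
\[
\Phi\colon T^*X\longrightarrow\cB=\Spec\cA
\]
has irreducible general fibre. An equidimensional morphism to a normal variety is open. The image of $\Phi$ is therefore an open cone containing the vertex, so $\Phi$ is surjective. \qed

\begin{remark}\label{rem.intrinsic}
A rational function on $\cB$ with regular pull-back is regular, because $\Phi$ is surjective and equidimensional. So $\cA=S(X)$ whenever $S(X)$ has transcendence degree $n$. In particular we recover the fibration of Theorem~\ref{thm.BEHLV}.
\end{remark}

\section{Modular interpretation and Hitchin morphism}\label{s.modular}

In this section $v$ is stable. Then $\theta$ has no non-zero fixed vector in the reductive algebra $\fg^v$, so $\fg^v$ is a Cartan subalgebra. In particular:
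\begin{equation}\label{eq.regular}
\text{no non-zero nilpotent element of $\fg$ commutes with $v$.}
\end{equation}

\subsection{A parahoric subgroup}

Invariant polynomials take values in $\CC[[z]]$ on any parahoric subalgebra of $\hat\fg$. Hence its homogeneous elements of negative degree are nilpotent.

\begin{lemma}
The subspace $\hat\fp=z^{-1}\fa\oplus\fp\oplus\prod_{j\geq1}z^j\fg_j$ is a parahoric subalgebra of $\hat\fg$. Its orthogonal is $\hat\fn=\fn\oplus z\fa^\perp\oplus\prod_{j\geq2}z^j\fg_j$.
\end{lemma}

\begin{proof}
We may assume that the base point lies in $X$. By \eqref{eq.na}, the $\fp$-module $\fa$ is generated by highest weight vectors of $\fg_{-1}$. By Facts~\ref{facts.Kac}, the subalgebra generated by $\hat\fp$ is thus the standard parabolic subalgebra of a set of nodes. This set is proper: otherwise $\fa=\fg_{-1}$, and then $v=0$. So the subalgebra is parahoric, and $[\fa,\fa]$ consists of nilpotent elements.

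By \eqref{eq.na} and \eqref{eq.cotangent} we have $[\fa,[\fa,v]]=0$. So $[\fa,\fa]$ commutes with $v$, and it vanishes by \eqref{eq.regular}. Finally $[\fa,\fg_1]$ is orthogonal to $\fn$, hence contained in $\fp$. Thus $\hat\fp$ is already a subalgebra. The formula for $\hat\fn$ is immediate.
\end{proof}

Let $\hat P\subset\hat G$ be the parahoric subgroup. The $K$-orbit of the base point of $\hat G/\hat P$ is $Y$. Let $\Bun$ be the stack of $\mu_m$-equivariant $G$-bundles on $\PP^1_z\setminus\{0\}$, with an equivariant trivialisation of the fibre at $\infty$ and a $\hat P$-structure at $0$. Put
\[
\hat G_-=\ker\bigl(G(\CC[t])^{\mu_m}\to K\bigr).
\]
We use uniformisation \cite{Hei} and the Birkhoff decomposition \cite{Kum} in the following form.

\begin{facts}\label{facts.Bun}
The stack $\Bun$ is smooth, connected and isomorphic to $[\hat G_-\backslash\hat G/\hat P]$. Each $\hat G_-$-orbit in $\hat G/\hat P$ contains exactly one point whose parahoric subalgebra is graded, say $\hat\fq=\prod z^j\fq_j$. The stabiliser of this point is unipotent, with Lie algebra $\bigoplus_{j<0}z^j\fq_j$. These points form the flag varieties $Y_w=Kw\hat P/\hat P$, where $w$ runs over the affine Weyl group. The subset $\hat G_-Y$ is open.
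\end{facts}

\subsection{Higgs bundles}

Consider pairs $(\cP,L\,dz/z)$, where $\cP\in\Bun$ and $L$ is an invariant section of $\ad\cP$ on $\CC^*$ such that
\[
L\in\hat\fn\ \text{ at }0,\qquad L=zv+O(1)\ \text{ at }\infty .
\]
For an invariant polynomial $f$, the function $f(L)$ is a polynomial in $z$. Its coefficients define the \emph{Hitchin morphism}.

\begin{proposition}\label{prop.moduli}
These pairs form a smooth symplectic algebraic space, which contains $T^*X$ as a symplectic open subset. On $T^*X$ the Hitchin morphism is given by the functions \eqref{eq.hamiltonians}.
\end{proposition}

\begin{proof}
Let $g$ be an automorphism of a pair. The coefficients of its characteristic polynomial on $\ad\cP$ are regular on $\PP^1$, hence constant. Since $g(\infty)=1$, it acts unipotently. Near $\infty$ it centralises the regular semisimple element $tL$. So $g=1$.

Let $\Bun'\to\Bun$ be the $\fg_{-1}$-torsor of extensions of the trivialisation modulo $t^2$. By Serre duality, $T^*\Bun'$ parametrises Higgs fields as above with an arbitrary leading coefficient in $V$. This coefficient is the moment map of $\fg_{-1}$. So our stack is the Hamiltonian reduction of $T^*\Bun'$ at $v$. As its points have no automorphisms, it is a smooth symplectic algebraic space.

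For $y\in Y$, the Higgs fields on the corresponding bundle are the elements of $zv+\fg[t]$ lying in $\hat\fn_y$. They exist if and only if $\langle v,\fa_y\rangle=0$, and then they are
\[
L=zv+\xi,\qquad\xi\in\fn_y .
\]
The automorphism $\exp(ta)$ of the bundle, $a\in\fa_y$, sends $L$ to $zv+\xi+[a,v]$. By \eqref{eq.cotangent} and Facts~\ref{facts.Bun} we obtain an open embedding of $T^*X$. The trivial bundles give a map $Y\to\Bun'$, along which the Liouville form pulls back to that of $T^*Y$. Hence the embedding is symplectic. The last statement is clear.
\end{proof}

Let $\cM$ be the connected component containing $T^*X$. The elements of $\cA_0$ extend to $\cM$, and by normality so do those of $\cA$. The resulting map $\cM\to\cB$ is the \emph{normalised Hitchin morphism}. This proves Theorem~\ref{thm.modular}(1).

\begin{lemma}\label{lem.extension}
Let $R=k[[\pi]]$ with $k\supset\CC$ algebraically closed, and let $E$ be its fraction field. Let $b\in\cB(\CC)$. After a finite extension of $E$, every $E$-point of $\Phi^{-1}(b)$ extends to an $R$-point of $\cM$.
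\end{lemma}

\begin{proof}
Represent the point by $(y,L)$ with $L=zv+\xi$. Let $L_0=zv+\xi_0$ come from a complex point of $\Phi^{-1}(b)$.

\emph{Step 1. Extension of the bundle.} The elements $L$ and $L_0$ are regular semisimple over $E(z)$ and have the same invariants. Both are $\mu_m$-invariant, so their transporter descends to a torsor under a torus over $E(z^m)$. This torsor is trivial over the $C_1$ field $\bar E(z^m)$. After a finite extension of $E$ we thus have $L=g\cdot L_0$ with $g\in G(E(z))^{\mu_m}$.

Use $g$ to glue two equivariant Higgs bundles: the trivial bundle with field $L$ on $\PP^1_E$, and the trivial bundle with field $L_0$ near the generic point of the special fibre of $\PP^1_R$. The result is defined outside finitely many closed points. As $G$ is reductive, the bundle extends to the regular surface $\PP^1_R$ \cite[Theorem 6.13]{CS}. The $\mu_m$-action and the Higgs field extend by normality.

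\emph{Step 2. Extension of the structures at $\infty$ and $0$.} The conjugacy class of a homomorphism $\mu_m\to G\rtimes\mu_m$ is constant in connected families. So the bundle is equivariantly trivial over $R[[t]]$ and over $R[[z]]$. Fix such trivialisations.

At $\infty$, the leading coefficient of the Higgs field is some $v'\in V(R)$. The given trivialisation over $E$ is an element $\gamma\in K(E)$ with $\gamma\cdot v=v'$. The orbit map of the stable vector $v$ is proper, so $\gamma\in K(R)$.

At $0$, the old and new trivialisations differ by an element of $G(E[[z]])^{\mu_m}$. This group preserves $Y\subset\hat G/\hat P$. So the parahoric structure is a point $y'\in Y(E)=Y(R)$. The condition that the Higgs field lies in $\hat\fn_{y'}$ is closed, so it holds over $R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.modular}(2)}

By spreading out, it suffices to treat a very general fibre $F$ of $\Phi$. Let $\hat F\supset F$ be the connected component of the fibre of $\cM\to\cB$ containing it. Then $\hat F$ is smooth, and Hamiltonian vector fields trivialise its tangent bundle. Let $\eta_1,\dots,\eta_n$ be the dual $1$-forms, and let $\bar F$ be a smooth projective compactification of $F$.

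Apply Lemma~\ref{lem.extension} at the generic points of the boundary divisors of $\bar F$. A function or a $1$-form is regular along a divisor if it becomes regular after a finite extension of the valuation ring. Hence all regular functions and $1$-forms on $\hat F$ extend to $\bar F$. In particular $h^0(\bar F,\Omega^1)\geq n$, and regular functions on $\hat F$ are constant.

Conversely, a pluricanonical form on $\bar F$ is regular on $\hat F$, since $\hat F\dashrightarrow\bar F$ is defined in codimension one. It is thus a constant multiple of a power of $\eta_1\wedge\dots\wedge\eta_n$. So $\bar F$ has Kodaira dimension $0$ and irregularity at least $n$. By Kawamata's theorem \cite{Kaw}, its Albanese map $\bar F\to A$ is birational. The $\eta_i$ are pulled back from $A$, so $F\to A$ is \'etale and birational. Hence it is an open embedding. \qed

\begin{remark}\label{rem.codim}
The embedding extends to a morphism $\hat F\to A$, because $\hat F$ is smooth. By Lemma~\ref{lem.extension} its image contains the generic point of every divisor. So if $\cM\setminus T^*X$ has codimension at least two, then so does $A\setminus F$. In that case all elements of $S(X)$ are constant on $F$, and $S(X)=\cA$ by Remark~\ref{rem.intrinsic}.
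\end{remark}

\section{The sporadic linear sections}

This section proves Theorem~\ref{thm.sporadic} by showing that $\cM\setminus T^*X$ contains no divisor.

\subsection{The boundary strata}

Let $\hat\fq=\prod z^j\fq_j$ be the parahoric subalgebra of a point of $Y_w$, and let $\hat\fr=\prod z^j\fr_j$ be its orthogonal, that is, its pronilpotent radical. Put
\[
d_j=\dim\fr_{-j}-\dim\fq_{-j-1}\qquad(j\geq0).
\]

\begin{lemma}\label{lem.strata}
Suppose that the part of $\cM$ lying over $\hat G_-Y_w$ is non-empty. Then $d_j\geq0$ for all $j$, and this part has pure codimension $\sum_{j\geq1}d_j$.
\end{lemma}

\begin{proof}
A point of $Y_w$ carries a Higgs field if and only if $v\in\fr_1=\fq_{-1}^\perp$. At such a point $\ad v$ maps $\fq_{-j-1}$ to $\fr_{-j}$, and this map is injective by \eqref{eq.regular}. So $d_j\geq0$. For $j=0$, injectivity says that the equations $\langle v,\fq_{-1}\rangle=0$ on $Y_w$ are transversal. Their zero locus thus has pure dimension $d_0$.

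Over each of its points the Higgs fields form an affine space of dimension $\sum_{j\geq0}\dim\fr_{-j}$, on which the stabiliser acts freely. The quotient has dimension $\sum_{j\geq0}d_j$. This sum is the dimension of $\Bun$ at the given point. It is therefore independent of $w$, and for $w=1$ it equals $n$. So the stratum has dimension $d_0+n=2n-\sum_{j\geq1}d_j$.
\end{proof}

\subsection{A quadratic identity}

We now place ourselves in one of the six cases, with the notation of Example~\ref{ex.linear}. Then $\hat P$ is the maximal parahoric subgroup attached to $\alpha$. Its Levi algebra $\fl$ has the diagram $\Gamma_c(Y)\setminus\{\alpha\}$.

Identify the real Cartan subalgebra of the affine Kac--Moody algebra with its dual, so that long roots have square length $2$. Let $\delta$ be the primitive positive imaginary root and $\rho$ a Weyl vector. Choose a vector $o$ such that each root $a$ has degree $(a,o)$.

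For a vector $x$, let $\bar x$ be its orthogonal projection to the span of the roots of $\fl$, and write $\bar x=\sum x_i$ according to the simple factors of $\fl$. Define numbers $h_i$ by
\[
\sum_{a\in\Delta^+(\fl)}(a,x)^2=\sum h_i|x_i|^2 .
\]
Thus $h_i=k+1$ for a factor $A_k$ with long roots, and $h_i=(k+1)/2$ for a factor $\tilde A_k$ with roots of square length $1$. Put
\[
\kappa=\frac{(\rho,\delta)}{(o,\delta)},\qquad Q(\bar x)=\sum(\kappa-h_i)|x_i|^2 .
\]

\begin{lemma}\label{lem.quadratic}
For $x=w^{-1}o$ we have
\[
\sum_{j\geq1}j(j+1)d_j=Q(\bar x)-Q(\bar o).
\]
\end{lemma}

\begin{proof}
Multiplying $w$ on the right by an element of the Weyl group of $\fl$, we may assume that $x$ is dominant for $\fl$. For $j\geq1$, the dimension of $\fr_{-j}$ is the number of positive roots $a$ with $(a,x)=-j$. The difference $l_j=\dim\fq_{-j}-\dim\fr_{-j}$ is the number of roots of $\fl$ with $(a,x)=j$. The left hand side equals
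\[
\sum_{j\geq1}\bigl(2j\dim\fr_{-j}+jl_j-j^2l_j\bigr).
\]
The positive roots $a$ with $wa<0$ have sum $\rho-w^{-1}\rho$. Hence $\sum j\dim\fr_{-j}=(\rho,o-x)$, and the left hand side is
\[
2(\rho,o)-2(\rho-\rho_\fl,x)-\sum h_i|x_i|^2 .
\]
It vanishes for $w=1$.

Write $x-o=\bar x-\bar o+s\delta$. From $|x|^2=|o|^2$ we get $2s(o,\delta)=|\bar o|^2-|\bar x|^2$. Since $\rho-\rho_\fl$ is orthogonal to the roots of $\fl$, we obtain
\[
-2(\rho-\rho_\fl,x-o)=-2s(\rho,\delta)=\kappa(|\bar x|^2-|\bar o|^2).
\]
The formula follows.
\end{proof}

Let $Q^*(\bar x)=\sum|x_i|^2/(\kappa-h_i)$ be the dual form. The vector $\bar o$ is the first fundamental weight of the factor $A_c$, which we list first. The components of $-\bar\alpha$ are the fundamental coweights of the neighbours of $\alpha$. The Dynkin diagrams give the following values.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|c|l|c|c|c|c}
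Y&c&\Gamma_c(Y)&\fl&\kappa&\kappa-h_i&Q(\bar o)&Q^*(\bar\alpha)\\ \hline
\LG(4,8)&1&E_6^{(2)}&A_1\tilde A_3&6&4,4&2&1/2\\
\Gr(4,8)&1&E_7^{(1)}&A_1A_3A_3&9&7,5,5&7/2&13/35\\
\Gr(3,9)&1&E_8^{(1)}&A_1A_2A_5&10&8,7,4&4&41/112\\
\OG(8,16)&1&E_8^{(1)}&A_1A_7&15&13,7&13/2&23/91\\
\OG(5,10)&4&E_8^{(1)}&A_4A_4&15/2&5/2,5/2&2&4/5\\
\LG(3,6)&2&F_4^{(1)}&A_2\tilde A_2&9/2&3/2,3&1&8/9
\end{array}
\]
For instance, in the third line $Q^*(\bar\alpha)=\frac{1/2}{8}+\frac{2/3}{7}+\frac{5/6}{4}$. Let $\epsilon=c/(c+1)$; this is the ratio of the coefficients of $\beta$ and $\alpha$ in $\delta$. In every line $Q$ is positive definite and
\begin{equation}\label{eq.table}
Q^*(\bar\alpha)\,(Q(\bar o)+2)<(1+\epsilon)^2 .
\end{equation}

\subsection{Proof of Theorem \ref{thm.sporadic}}

Since $T^*X$ is dense in $\cM$, by Remark~\ref{rem.codim} it suffices to exclude a stratum of codimension one. By Lemma~\ref{lem.strata}, such a stratum has $d_j=1$ for a single $j\geq1$, and $d_i=0$ for the other $i\geq1$. By Lemma~\ref{lem.quadratic},
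\[
Q(\bar x)=Q(\bar o)+j(j+1).
\]
Among the roots in which $\alpha$ has a coefficient $p\geq1$, choose $a$ with $(a,x)$ minimal. Since $\fr_{-j}\neq0$, we have $(a,x)\leq-j$. Now $(a,x)=(\bar a,\bar x)+p\epsilon$, so the Cauchy--Schwarz inequality gives
\[
(j+p\epsilon)^2\leq Q^*(\bar a)\bigl(Q(\bar o)+j(j+1)\bigr).
\]
If $Q^*(\bar a)\leq1$, the left side minus the right side is non-decreasing in $j$, because $\epsilon\geq1/2$. In that case
\begin{equation}\label{eq.contradiction}
(1+p\epsilon)^2\leq Q^*(\bar a)(Q(\bar o)+2).
\end{equation}

Suppose that $p=1$. Then $\bar a$ is a weight of the irreducible $\fl$-module of lowest weight $\bar\alpha$. Hence $Q^*(\bar a)\leq Q^*(\bar\alpha)<1$, and \eqref{eq.contradiction} contradicts \eqref{eq.table}.

Suppose that $p\geq2$ and that we are in one of the first five lines. Since $|\bar a|^2\leq2$, we have $Q^*(\bar a)\leq2/\min(\kappa-h_i)<1$. By the table, the right side of \eqref{eq.contradiction} is then at most $16/5$. The left side is at least $4$, a contradiction.

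In the last line the set of real roots is stable under $a\mapsto\pm a+\delta$, and $\alpha$ has coefficient $3$ in $\delta$. If $3\nmid p$, we get again $Q^*(\bar a)\leq Q^*(\bar\alpha)$, contradicting \eqref{eq.table}. If $3\mid p$, then $\bar a$ is a root of $\fl$ with $(\bar a,x)\leq(a,x)-2$. Since all $d_i$ are non-negative, $\hat\fr$ is non-zero in degree $(\bar a,x)+1$. This contradicts the choice of $a$. \qed

\section{Complete intersections}\label{s.ci}

Let $X\subset Y$ be as in Theorem~\ref{thm.trichotomy}, with equations $s_1,\dots,s_c$ of degrees $e_1,\dots,e_c$, and put $e=\sum e_i$. If all $e_i=1$, we assume that $c\geq\df(Y)$. By the Lefschetz theorem, $\cO_X(1)$ generates $\operatorname{Pic}X$. Recall that $T_X$ is big if and only if $H^0(X,S^kT_X(-l))\neq0$ for some $k,l>0$.

\subsection{A discriminant}

Fix $y\in Y$, with stabiliser $P$. Let $D\subset T_yY$ be spanned by the root vectors in which $\alpha$ has coefficient $-1$. Since $\alpha$ is long, the lines through $y$ form the closed orbit $\cC\subset\PP(D)$ of the Levi subgroup \cite{LM}. Put $p=\dim\cC$. The index of $Y$ is $p+2$, so our assumption on the index of $X$ reads $e\leq p$.

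Let $\tau$ be the diagonal entry at $\alpha$ of the inverse Cartan matrix. The fundamental coweight of $\alpha$ acts with weight $1$ on $D^*$ and with weight $-\tau$ on $\cO(1)_y$. One has $\tau=k(N-k)/N$ for $\Gr(k,N)$, $\tau=k/2$ for $\LG(k,2k)$, $\tau=k/4$ for $\OG(k,2k)$, and $\tau=k$ for the other $\OG(k,N)$. In the exceptional types $\tau\geq4/3$. Thus
\begin{equation}\label{eq.tau}
\tau\geq1,\ \text{ with equality if and only if $Y$ is a quadric.}
\end{equation}

Let $J_i$ be the $P$-module of restrictions, to the union of the lines through $y$, of the sections of $\cO_Y(e_i)$ vanishing at $y$. By Taylor expansion, an element of $J_i$ is an arbitrary sequence $(s_{i1},\dots,s_{ie_i})$ of forms on $\cC$ with $\deg s_{ij}=j$. Let
\[
\Delta\subset D^*\oplus J_1\oplus\dots\oplus J_c
\]
be the locus where the $e+1$ forms $(\xi,s_{ij})$ have a common zero on $\cC$ at which their differentials are linearly dependent. It is closed and $P$-stable. It is irreducible, because the conditions are linear of constant rank once the zero and the linear relation are fixed.

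\begin{lemma}
The locus $\Delta$ is a hypersurface. Its equation has some degree $k_0>0$ in $\xi$ and some degree $k_{ij}\geq0$ in $s_{ij}$, and $k_{i1}=k_0$.
\end{lemma}

\begin{proof}
General forms $s_{ij}$ cut out a non-empty smooth subvariety $\cC'\subset\cC$. The corresponding slice of $\Delta$ is the cone over the dual variety of $\cC'$. We must show that $\cC'$ has dual defect zero.

A general hyperplane section lowers a positive defect by one and preserves defect zero \cite{Tev}. This settles the linear case. If some form has degree at least two, we can add to it an arbitrary quadratic term at a given point of $\cC'$. This produces a tangent hyperplane with non-degenerate Hessian, so the defect is again zero.

Finally, $\Delta$ is stable under scaling each form and under permuting the linear forms $\xi,s_{11},\dots,s_{c1}$.
\end{proof}

Evaluate the equation of $\Delta$ on a covector $\xi$ and on the equations of $X$. The result does not change when we add to $\xi$ a multiple of $s_{i1}=ds_i|_D$. We obtain a section
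\[
\sigma\in H^0(X,S^{k_0}T_X(b)).
\]
Comparing weights gives $-\tau b=k_0+\sum k_{ij}(j-\tau e_i)$, that is,
\begin{equation}\label{eq.b}
\tau b=k_0(\tau e-c-1)+\sum_{i}\sum_{j\geq2}k_{ij}(\tau e_i-j).
\end{equation}
By a \emph{lifted line} we mean the image in $T^*X$ of a section of $\Omega_X|_\ell$, where $\ell\subset X$ is a free line.

\begin{lemma}\label{lem.lifted}
The zero locus $\cD\subset T^*X$ of $\sigma$ is a non-empty divisor, equal to the closure of the union of the lifted lines.
\end{lemma}

\begin{proof}
For $y\in X$, the forms $s_{ij}$ cut out the scheme of lines of $X$ through $y$. Their differentials are independent at $[\ell]$ if and only if $\ell$ is free. In that case
\[
T_X|_\ell\cong\cO(2)\oplus\cO(1)^{p-e}\oplus\cO^{n-1-p+e},
\]
and the affine tangent space of this scheme is the fibre of the positive part. A covector annihilates that fibre if and only if it extends to a section of $\Omega_X|_\ell$. So $\cD$ is the union of the lifted lines and of the covectors annihilating a non-free line.

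For a fixed line, the differentials of the $s_{ij}$ form an arbitrary $e\times p$ matrix, which drops rank in codimension $p-e+1$. The expected dimension of the family of lines is $n-1+p-e$. As $X$ is general, the non-free lines thus form a family of dimension at most $n-2$. They contribute to $\cD$ a subset of dimension at most $2n-2$.

All lines through a general point are free, and a dual variety is a proper subvariety, so $\sigma\neq0$. Since $k_0>0$, the locus $\cD$ is non-empty of pure dimension $2n-1$. The lemma follows.
\end{proof}

The first part of the next statement is known \cite{HLS,FL}.

\begin{proposition}\label{prop.sign}
The bundle $T_X$ is big if and only if $b<0$. If $b>0$, then $T^*X$ is not completely integrable.
\end{proposition}

\begin{proof}
If $b<0$, the section $\sigma$ shows that $T_X$ is big. Conversely, if $T_X$ is big, some prime divisor of $T^*X$ is defined by a section of $S^kT_X(-l)$ with $l>0$. This section vanishes on every lifted line, so the prime divisor is $\cD$. Then $\sigma$ is a constant multiple of a power of that section, and $b<0$.

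Now let $f_1,\dots,f_n\in S(X)$ be independent and commuting. A lifted line is compact, so the Hamiltonian flow of $f_i$ is defined on it for small times. Its image is a rational curve of degree one over a nearby line, hence again a lifted line. By Lemma~\ref{lem.lifted}, the Hamiltonian vector fields of the $f_i$ are tangent to every component of $\cD$.

Suppose that a component dominates $\CC^n$ under $(f_1,\dots,f_n)$. At a general point of it, these $n$ vector fields are independent and tangent to a fibre of dimension $n-1$. This is absurd. So a non-zero element of $S(X)$ vanishes on $\cD$, and we may take it homogeneous. A power of it is divisible by $\sigma$, and the quotient is a non-zero section of some $S^kT_X(-b)$. If $b>0$, then $T_X$ is big, contradicting the first part.
\end{proof}

\subsection{Proof of Theorem \ref{thm.trichotomy}}

Suppose that some $e_i\geq2$, so that $e\geq c+1$. By \eqref{eq.tau} and \eqref{eq.b} we have $b>0$, unless $Y$ is a quadric and $e=c+1$. Now (1) follows from Proposition~\ref{prop.sign} and Theorem~\ref{thm.BEHLV}.

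Suppose that all $e_i=1$. By \eqref{eq.b}, the integer $b$ has the sign of $c\tau-c-1$. If $C$ is the Cartan matrix of $Y$, the Cartan matrix of $\Gamma_c(Y)$ has determinant
\[
(c+1-c\tau)\det C .
\]
It is symmetrisable, and deleting the node $\beta$ leaves a diagram of finite type. So $\Gamma_c(Y)$ is of finite, affine or indefinite type according as $b<0$, $b=0$ or $b>0$. Then (2) follows from Proposition~\ref{prop.sign}, Example~\ref{ex.linear} and Theorem~\ref{thm.fibration}. \qed

\end{document}
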